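\documentclass[a4paper,11pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\II}{I}

\begin{document}
\title{Liftable sets and realization of unramified local extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $S$ be a set of at least two prime numbers and $\Q_S$ the maximal extension of $\Q$ unramified outside $S$ and $\infty$. We prove that the residue field of $\Q_S$ at every prime outside $S$ is algebraically closed, so that every Frobenius element generates a copy of $\widehat\Z$. Together with the theorem of Chenevier and Clozel on the primes in $S$, this determines all decomposition groups of $\Q_S/\Q$ and shows that $\Q_S$ has cohomological dimension at most one. The main tool is a density theorem for subsets of finite fields which lift to configurations with good reduction outside a single prime.
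\end{abstract}

\section{Introduction}

This paper concerns the local extensions that can be realized by number fields whose ramification is confined to a fixed finite set. It has two parts. In the first we show that many configurations of points in a finite field lift to configurations with good reduction outside one prime. In the second we deduce that two ramified primes suffice to realize every unramified local extension at every other prime.

\subsection*{Liftable sets}

Let $p\ne q$ be primes. Let $\cO$ be the integral closure of $\Z[1/p]$ in $\Q_{\{p\}}$, and fix a prime $w$ of $\overline\Q$ above $q$, with residue field $\overline\F_q$. Call a finite set $T\subset\overline\F_q$ \emph{liftable} if, after a substitution $x\mapsto ux+v$ with $u\in\overline\F_q^{\,*}$ and $v\in\overline\F_q$, it is the reduction modulo $w$ of a subset of $\cO$ in which any two distinct elements differ by a unit.

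Liftable sets can be built from $\{0,1\}$ by M\"obius transformations and extraction of $p$-th roots. This is the construction of the higher circular units of Anderson and Ihara \cite{AI}. The difficulty is to control the field in which such a set lies, since each root extraction may enlarge it. For $j\ge1$ put
\[ M=p^j,\qquad k=k_j=\F_q(\mu_M),\qquad Q=|k|. \]

\begin{thm}\label{thm:dens}
Let $N\ge1$ and $\eps>0$. If $j$ is sufficiently large, there are at least $Q^{N-\eps}$ points $y\in k^N$ for which $\{0\}\cup\mu_My_1\cup\dots\cup\mu_My_N$ is liftable.
\end{thm}

The proof starts from the observation that a liftable subset of $k$ of maximal size is exactly equidistributed among the cosets of the $M$-th powers. Root extraction therefore defines a Markov chain on the sets of maximal size. A stationary random set is symmetric about a centre, and we show that a fairly long sample of its points does not reveal this centre. By an inverse theorem (Theorem \ref{thm:centres}), this forces further sample points to be spread over almost the whole field.

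The inverse theorem rests on the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT1,GGMT2}. We need it in the range of moderate growth, where Cohen and Zakharov \cite{CZ} have proved a structure theorem for sets $B\subset\F_2^n$ with $|B+B|\le|B|^{2-\eta}$. Our setting includes odd characteristic and controls only a sparse set of sums, so we prove the version we need (Proposition \ref{prop:moderate}).

\subsection*{Realization with finitely many ramified primes}

For a set $S$ of primes of a number field $K$, let $K_S$ be the maximal extension of $K$ unramified outside $S$. For a prime $\fp$ of $K$, write $(K_S)_\fp$ for the compositum of $K_S$ and $K_\fp$ in $\overline{K_\fp}$. As Chenevier and Clozel record in the introduction of \cite{CC}, the decomposition groups of $\Q_S/\Q$ are commonly expected to be as large as the restriction on ramification permits. Our main result confirms this at the unramified primes as soon as two primes may ramify.

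\begin{thm}\label{thm:main}
Let $K$ be a number field. Let $S$ be a set of primes of $K$ containing the archimedean primes and all primes above two distinct prime numbers $p$ and $\ell$. Then
\[ (K_S)_\fp=K_\fp^{\nr}\qquad\text{for every }\fp\notin S. \]
Equivalently, every Frobenius element of $\mathrm{Gal}(K_S/K)$ generates a closed subgroup isomorphic to $\widehat\Z$.
\end{thm}

For example, given a prime $q\ge5$ and an integer $m\geq 1$, there is a number field unramified outside $2$, $3$ and $\infty$ in which the residue degree of $q$ is divisible by $m$. The theorem of Chenevier and Clozel \cite[Th\'eor\`eme A]{CC} states that $(\Q_S)_p=\overline{\Q_p}$ whenever $p\in S$ and $|S|\ge2$. Combining the two results gives the following.

\begin{cor}\label{cor:main}
Let $K$ and $S$ be as in Theorem \ref{thm:main}.
\begin{itemize}
\item[(i)] If $S$ is the pull-back of a set of primes of $\Q$, then
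\[ (K_S)_\fp=\begin{cases}\overline{K_\fp}&\text{if }\fp\in S,\\ K_\fp^{\nr}&\text{if }\fp\notin S.\end{cases} \]
\item[(ii)] Every algebraic extension of $K_S$ has trivial Brauer group. Hence the absolute Galois group of $K_S$ has cohomological dimension at most one, that is, it is projective.
\end{itemize}
\end{cor}

The cyclotomic tower gives the pro-$p$ and pro-$\ell$ parts of Theorem \ref{thm:main}. The problem lies in the remaining primes, which are not invertible in $\cO_{K,S}$. We use the $\ell$-division fields of the Jacobians of the curves $v^p=\prod_i(x-a_i)$, where the $a_i\in\cO$ have unit differences. Specializing covers of configuration spaces at such points is a familiar source of fields with little ramification; see Roberts and Venkatesh \cite{RV}. Theorem \ref{thm:dens} supplies enough specializations to control a given Frobenius element.

We now compare with earlier realization results. Sets $S$ of density one are treated in \cite[9.4.3]{NSW}. Ivanov treated stable sets \cite{Iv1}, and then all sets containing a Chebotarev set up to density zero \cite{Iv2}. All of these sets are infinite. For finite $S$, Schmidt \cite{Sch} obtains pro-$p$ results after enlarging $S$. The automorphic method of Chenevier \cite{Ch} and Chenevier--Clozel \cite{CC} handles the primes in $S$ but, as is pointed out in \cite{Iv2}, gives no control of the unramified extensions. To our knowledge, the equality $(K_S)_\fp=K_\fp^{\nr}$ was not known for any finite $S$ and any $\fp\notin S$. Unlike \cite{Iv2}, we do not obtain solvable extensions or prescribe split primes. We also do not treat the case of a single ramified prime.

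\subsection*{Notation}

For a set $S$ of prime numbers, $\Q_S$ is allowed to ramify at $\infty$. Multiplicative characters are extended by $\chi(0)=0$. Logarithms are natural. Random variables take finitely many values, $\HH$ denotes Shannon entropy and $\II$ mutual information. The symbol $\E_{x\in A}$ denotes the uniform average. If $W$ is a subspace, then $X+W$ denotes the coset of $X$, regarded as a random variable. Subspaces are linear unless they are called affine.

We always take $j$ so large that $[k_{j+1}:k_j]=p$. Then every element of $k_j$ is a $p$-th power in $k_{j+1}$. The degree $[k_j:\F_q]$ divides $(p-1)p^{j-1}$, and $\log Q\asymp M$, with constants depending on $p$ and $q$.

\subsection*{Outline of the paper}

Section \ref{sec:lift} studies liftable sets of maximal size and the Markov chain on them. Section \ref{sec:sums} contains the additive combinatorics. In Section \ref{sec:centres} we prove the inverse theorem and deduce Theorem \ref{thm:dens}. Theorem \ref{thm:main} and Corollary \ref{cor:main} are proved in Section \ref{sec:real}.

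\section{Liftable sets and their pull-backs}\label{sec:lift}

\begin{lm}\label{lm:ops}
Subsets and affine images of liftable sets are liftable. If $T$ is liftable and $0\in T$, then so are $\{y\in\overline\F_q: y^{p^i}\in T\}$ for every $i\geq 0$, and $\{0\}\cup\{x^{-1}:x\in T,\ x\ne0\}$.
\end{lm}

\begin{proof}
The first assertion is clear. For the others we may rescale $T$ and assume that it is the reduction of a set $\tilde T\subset\cO$ which contains $0$ and has unit differences. The nonzero elements of $\tilde T$ are units, so their $p^i$-th roots are units of $\cO$. Let $y\ne y'$ be two such roots. Either $y-y'$ divides the unit $y^{p^i}-y'^{p^i}$, or $y-y'=(1-\zeta)y$ for a root of unity $\zeta\neq1$ of $p$-power order. In both cases $y-y'$ is a unit. For inversion use $x^{-1}-x'^{-1}=(x'-x)/xx'$.
\end{proof}

Let $n_j$ be the largest cardinality of a liftable subset of $k_j$. Since $\{0\}\cup\mu_M$ is liftable, $n_j>M$.

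\begin{prop}\label{prop:max}
\begin{itemize}
\item[(i)] Let $T\subset k$ be liftable with $|T|=n_j$, and let $\chi\ne1$ be a character of $k^*$ with $\chi^M=1$. For distinct $a,b\in T$,
\[ \sum_{x\in T}\chi(x-a)=0,\qquad \sum_{x\in T}\chi(x-a)\overline{\chi(x-b)}=-1. \]
\item[(ii)] There is $\theta>0$ such that $\log n_j\ge M^\theta$ for all large $j$.
\end{itemize}
\end{prop}

\begin{proof}
Write $n=n_j$.

(i) For $u\in k^*$ the set $\{y\in k:a+uy^M\in T\}$ is liftable and has $1+M\,|(T-a)\cap uk^{*M}|$ elements. So each of the $M$ cosets of $k^{*M}$ contains at most $(n-1)/M$ elements of $T-a$, and hence exactly that many. This gives the first identity. The set
\[ T^b=\{0\}\cup\{(x-b)^{-1}:x\in T\sm\{b\}\} \]
is also liftable of size $n$, and it contains $a'=(a-b)^{-1}$. We have
\begin{equation}\label{eq:inv}
\frac1{x-b}-a'=-a'\,\frac{x-a}{x-b}.
\end{equation}
So the first identity for $(T^b,a')$ is the second identity for $(T,a,b)$.

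(ii) Among the liftable subsets of $k_{j+1}$ which meet $k_j$ in $n$ points, choose one, $T_1$, of maximal size. Put $T=T_1\cap k_j$ and $E=T_1\sm k_j$. Let $\psi$ run over the characters of $k_{j+1}^*$ of order $p$; they are trivial on $k_j^*$. For $a\in T$, the set $\{y\in k_{j+1}:a+y^p\in T_1\}$ is liftable, and by (i) it meets $k_j$ in $n$ points. Its size is $|T_1|+\sum_\psi\sum_{x\in T_1}\psi(x-a)$. By maximality,
\[ \sum_\psi\sum_{x\in E}\psi(x-a)\le-(p-1)(n-1). \]
Apply this to $T_1^b$ for $b\in T\sm\{a\}$ and use \eqref{eq:inv}. We get the same bound for $\sum_\psi\sum_{x\in E}\psi(x-a)\overline{\psi(x-b)}$. Therefore
\[ 0\le\sum_\psi\sum_{x\in E}\Big|\sum_{a\in T}\psi(x-a)\Big|^2\le(p-1)\,n\,\big(|E|-(n-1)^2\big). \]
Thus $n_{j+1}-1\ge(n_j-1)^2$. So $\log n_j\gg2^j$, and any $\theta<\log2/\log p$ works.
\end{proof}

These sets may still be much smaller than any fixed power of $Q$. The next proposition extracts from them the structure that we shall amplify.

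\begin{prop}\label{prop:hidden}
Fix $N\ge1$. For all large $j$ there are random variables $c\in k$ and $Y\in k^N$ with the following properties.
\begin{itemize}
\item[(i)] The set $\{0\}\cup\bigcup_i\mu_M(Y_i-c)$ is always liftable.
\item[(ii)] The law of $(c,Y)$ is invariant under permutations of the $Y_i$, and under $Y_i\mapsto c+\zeta_i(Y_i-c)$ for all $\zeta_1,\dots,\zeta_N\in\mu_M$.
\item[(iii)] $\HH(c)\ge(\log Q)^{\theta/2}\,(\II(c;Y)+1)$.
\end{itemize}
\end{prop}

\begin{proof}
Let $n=n_j$, and let $\mathcal T$ be the set of liftable $n$-element subsets of $k$. Given $T\in\mathcal T$, choose $a\in T$ and $c\in k$ uniformly and independently, and put
\[ T'=\{y\in k:a+(y-c)^M\in T\}. \]
By Lemma \ref{lm:ops} and Proposition \ref{prop:max}(i), $T'\in\mathcal T$. This defines a Markov chain on a finite set. Give $T$ a stationary law, so that $T$ and $T'$ have the same law.

Given $(T,a,c)$, let $x_1,x_2,\dots$ be uniform in $T$ and $y_1,y_2,\dots$ uniform in $T'$, all independent. Put $z_i=a+(y_i-c)^M\in T$. Write $\mathbf x_r=(x_1,\dots,x_r)$, and define $\mathbf y_r$ and $\mathbf z_r$ likewise. By stationarity $\HH(\mathbf x_r)=\HH(\mathbf y_r)$. Let $r\le r_0:=\lfloor\log n/(4\log M)\rfloor$.

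\emph{Step 1. We have $\HH(\mathbf z_r)\ge\HH(\mathbf y_r)-1$.} Let $\omega(t)=1+\sum_\chi\chi(t)$, with $\chi$ as in Proposition \ref{prop:max}(i). This is the number of $M$-th roots of $t$ in $k$. Given $T$, the density of $\mathbf z_r$ with respect to the uniform law on $T^r$ is $f(\mathbf z)=\E_{a\in T}\prod_i\omega(z_i-a)$.

By Proposition \ref{prop:max}(i), each matrix $(\chi(x-a))_{a,x\in T}$ has zero row sums and operator norm at most $\sqrt n$. So $A=(\omega(x-a)-1)_{a,x}$ has zero row sums, and $B=AA^t/n$ has norm at most $M^2$. Hence $\E_{a,b}|B_{ab}|\le M^2/\sqrt n$. Also
\[ 1+B_{ab}=\E_{x\in T}\,\omega(x-a)\omega(x-b)\in[0,M]. \]
It follows that
\[ \E(f-1)^2=\E_{a,b}(1+B_{ab})^r-1\le rM^{r+1}n^{-1/2}\le rMn^{-1/4}. \]
Thus the laws of $\mathbf z_r$ and $\mathbf x_r$ have total variation distance $\delta\le(rM)^{1/2}n^{-1/8}$. By Fano's inequality their entropies differ by at most $\delta r\log Q+\log2$. For large $j$ this is at most $1$, by Proposition \ref{prop:max}(ii).

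\emph{Step 2. We have $\gamma_r:=\HH(c\mid\mathbf y_r)\ge\frac12\log n$.} The tuple $\mathbf z_r-a=((y_i-c)^M)_{i\le r}$ is a function of $(c,\mathbf y_r)$ and is independent of $c$. Hence
\[ \HH(c,\mathbf y_r)\ge\log Q+\HH(\mathbf z_r-a)\ge\HH(a,\mathbf z_r). \]
By Step 1, $\gamma_r\ge\HH(a\mid\mathbf z_r)-1$. Given $(T,a)$, each $z_i$ takes any given value with probability at most $M/n$. So $\II(a;\mathbf z_r\mid T)\le r\log M$, and
\[ \HH(a\mid\mathbf z_r)\ge\HH(a\mid\mathbf z_r,T)\ge\log n-r\log M\ge\tfrac34\log n. \]

\emph{Step 3. Choice of a sample.} The sequence $\gamma_r$ is non-increasing, with $\gamma_0=\log Q$ and $\gamma_{r_0}\ge1$. So there is $r\le r_0-N$ with
\[ \gamma_r-\gamma_{r+N}\le\tau\gamma_r,\qquad \tau=\frac{\log\log Q}{\lfloor r_0/N\rfloor}. \]
Put $Y=(y_{r+1},\dots,y_{r+N})$. Then
\[ \II(c;Y\mid\mathbf y_r)+1\le\Big(\tau+\frac2{\log n}\Big)\gamma_r\le(\log Q)^{-\theta/2}\,\HH(c\mid\mathbf y_r) \]
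for large $j$. So (iii) holds after conditioning on a suitable value of $\mathbf y_r$. Properties (i) and (ii) hold under any such conditioning, because $T'-c$ is liftable, contains $0$ and is stable under $\mu_M$.
\end{proof}

\section{Sums of moderate growth}\label{sec:sums}

In this section and the next, $V$ is a finite-dimensional vector space over the prime field $\F_q$. For $V$-valued random variables put
\[ \mathrm d[X;Y]=\HH(X'-Y')-\tfrac12\HH(X)-\tfrac12\HH(Y), \]
where $X'$ and $Y'$ are independent copies of $X$ and $Y$. Let $U_W$ be uniform on the subspace $W$.

\begin{thm}[{\cite[Theorem 1.3]{GGMT2}}]\label{thm:pfr}
There is $C_0=C_0(q)$ such that for all $V$-valued $X$ and $Y$, some subspace $W$ satisfies $\mathrm d[X;U_W]\le C_0\,\mathrm d[X;Y]$.
\end{thm}

We combine this with the entropic Balog--Szemer\'edi--Gowers lemma, as in \cite{GGMT1}. Put $C_1=2C_0$.

\begin{lm}\label{lm:triple}
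Let $T_1+T_2+T_3=0$ and $\Delta=\sum_{a<b}\II(T_a;T_b)$. There is a random subspace $W$, which is a function of $T_3$, such that
\[ \HH(T_1+W\mid T_3)\le C_1\Delta,\qquad \E\log|W|\le\HH(T_1\mid T_3)+C_1\Delta. \]
\end{lm}

\begin{proof}
Let $h=\HH(T_1,T_2)$, so that $\Delta=2\sum_a\HH(T_a)-3h$. Let $(T_1',T_2')$ be a conditionally independent copy of $(T_1,T_2)$ given $T_3$, and put $D=T_1-T_2'=T_1'-T_2$. Submodularity gives
\[ \HH(D)+\HH(D,T_1,T_2)\le\HH(D,T_1)+\HH(D,T_2)\le2\HH(T_1)+2\HH(T_2). \]
Here $\HH(D,T_1,T_2)=2h-\HH(T_3)$. The average over $t$ of $\mathrm d[(T_1|T_3=t);(T_2|T_3=t)]$ equals $\HH(D\mid T_3)-h+\HH(T_3)$, and is therefore at most $\Delta$.

Now apply Theorem \ref{thm:pfr} for each $t$. For any $X$ we have $2\,\mathrm d[X;U_W]=2\HH(X+W)+\log|W|-\HH(X)$. This is at least $\HH(X+W)$, and also at least $\log|W|-\HH(X)$.
\end{proof}

In the next proof, the $q\times q$ array and the three linear forms on it are taken from \cite{GGMT2}. The iteration is modelled on channel polarization \cite{Ar}.

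\begin{prop}\label{prop:moderate}
Let $0<\eta<1$, and let $s$ be a sufficiently large integer in terms of $q$ and $\eta$. There is $\rho=\rho(q,\eta,s)>0$ with the following property. Let $B,B'\subset V$ satisfy $|B|\ge2$ and $\log|B'|\le s^{1-\eta}\log|B|$. Suppose that a proportion at least $|B|^{-\rho}$ of the tuples in $B^s$ have their sum in $B'$. Then some affine subspace $W$ satisfies $|B'\cap W|\ge(|B|\,|W|)^\rho$.
\end{prop}

\begin{proof}
Put $b=\log|B|$ and $\kappa=\rho b$. The constant $\rho$ is chosen last, as small as the inequalities below require. Let $(X_1,\dots,X_s)$ be uniform on the tuples in $B^s$ with sum in $B'$. It is exchangeable and has entropy at least $sb-\kappa$. So any set of coordinates has mutual information at most $\kappa$ with the remaining coordinates. In particular:
\begin{itemize}
\item[$(*)$] if $f$ and $f'$ depend on one set of coordinates and $f''$ on the others, then $\HH(f\mid f',f'')\ge\HH(f\mid f')-\kappa$.
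\end{itemize}

A \emph{source} of length $r$ is a pair $(A,Z)$ of functions on $V^r$, where $A$ is the sum of a non-empty set of coordinates and $Z$ is arbitrary. Its \emph{copies} $(A_i,Z_i)$ are its values on disjoint blocks of $r$ of the variables $X_1,\dots,X_s$. They are exchangeable. If $qr\le s$, put
\[ h=\HH(A_1\mid Z_1),\qquad \sigma=\HH(A_1,\dots,A_q\mid A_1+\dots+A_q,\ Z_1,\dots,Z_q). \]
Then $\sigma\le qh$ and $\sigma\le sb$.

If $q^2r\le s$, take an array of copies $(A_{ij},Z_{ij})$ with $1\le i,j\le q$. Let $R=(R_i)$ be its row sums, $U=(U_j)$ its column sums, $\Sigma$ its total sum, and $\mathbf Z=(Z_{ij})$. Put
\[ \iota=\II(U;R\mid\Sigma,\mathbf Z). \]
Finally set $c_0=1/(2q(1+3C_1))$ and $c_1=c_0/4q$.

\emph{Step 1. Suppose that $\iota>c_0\sigma$ and $\kappa\le2c_1\sigma$. Then there is a source of length $qr$ with $\sigma'\ge c_1\sigma$ and $\sigma'/h'\ge(1+c_1)\sigma/h$.}

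Let $P_j=A_1+\dots+A_j$. For $1\le j\le q$ consider the source $\big(P_j,(Z_1,\dots,Z_q,P_{j+1},\dots,P_q)\big)$, with invariants $h^{(j)}$ and $\sigma^{(j)}$. By the chain rule, $\sum_jh^{(j)}\le qh$.

The rows of the array give $q$ copies of each of these sources. Write $P_{ij}=A_{i1}+\dots+A_{ij}$ and $\Sigma_j=\sum_iP_{ij}=U_1+\dots+U_j$. Condition all entropies in this paragraph on $\mathbf Z$. Then
\[ \sigma^{(j)}=\HH(P_{\bullet j}\mid P_{\bullet,>j})-\HH(\Sigma_j\mid P_{\bullet,>j}). \]
The first terms sum to the entropy of the array $(A_{ij})$. For $j<q$, the variable $P_{\bullet,>j}$ determines $R$ and $\Sigma_{j+1},\dots,\Sigma_q$. So the second terms sum to at most $\HH(\Sigma)+\HH(U\mid R)=\HH(U)-\iota$. Using $(*)$ for each column, we obtain
\[ \sum_j\sigma^{(j)}\ge\HH((A_{ij})\mid U)+\iota\ge q(\sigma-\kappa)+\iota\ge q(1+2c_1)\sigma. \]
Hence some $j$ satisfies $\sigma^{(j)}-(1+c_1)(\sigma/h)h^{(j)}\ge c_1\sigma$. This is the required source.

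\emph{Step 2. There is a source with $\iota\le c_0\sigma$ and $\sigma\ge c_2b$, where $c_2=c_2(q,\eta)>0$.}

Put $\eta'=(q-q^{1-\eta/2})/2$, and choose an integer $J$ with $\eta'(1+c_1)^J>q$. Let $g(t)=\HH(X_1+\dots+X_t)$. For all $t\le s$, by $(*)$ and the lower bound on the total entropy,
\[ b/2\le b-\kappa\le g(t)\le g(s)+\kappa\le2s^{1-\eta}b. \]
Suppose that $g(qt)\ge q^{1-\eta/2}g(t)$ for all powers $t$ of $q$ with $t\le s/q^{J+2}$. Then some $t$ has $g(t)\ge(s/q^{J+2})^{1-\eta/2}b/2$, which is impossible for large $s$. So the inequality fails for one such $t$. The source $X_1+\dots+X_t$, with constant $Z$, has $h=g(t)$ and
\[ \sigma\ge q(g(t)-\kappa)-g(qt)\ge\eta'h. \]
Starting from this source, apply Step 1 as long as $\iota>c_0\sigma$. Since $\sigma/h\le q$, the process stops after fewer than $J$ steps. Throughout, $q^2r\le s$ and $\sigma\ge c_2b$, where $c_2=c_1^J\eta'/2$.

\emph{Step 3. Construction of the subspace.} Take the source of Step 2 and its array, and put
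\[ T_1=\sum_{i,j}jA_{ij},\qquad T_2=-\sum_{i,j}(i+j)A_{ij},\qquad T_3=\sum_{i,j}iA_{ij}. \]
As $T_1$ is a function of $U$ and $T_3$ is a function of $R$, we have $\II(T_1;T_3\mid\Sigma,\mathbf Z)\le\iota$. Any two of the forms $j$, $-i-j$, $i$ are coordinates on $(\Z/q)^2$. So by exchangeability the same bound holds for the other two pairs. Apply Lemma \ref{lm:triple} conditionally on $(\Sigma,\mathbf Z)$. We get a subspace $W_0$, which is a function of $(\Sigma,\mathbf Z,T_3)$, with
\[ \HH(T_1+W_0\mid\Sigma,\mathbf Z,T_3)\le3C_1\iota,\qquad\E\log|W_0|\le sb+3C_1\iota\le2sb. \]

Let $\mathcal C=(\Sigma,\mathbf Z,U_2,\dots,U_{q-1},T_3,T_1+W_0)$. Since $T_1=U_1+\sum_{j=2}^{q-1}jU_j$, the coset $U_1+W_0$ is a function of $\mathcal C$. Moreover
\[ \HH(U_1\mid\mathcal C)\ge\HH(U_1\mid\Sigma,\mathbf Z,U_2,\dots,U_{q-1})-(1+3C_1)\iota. \]
To bound the first term on the right, condition further on $A_{11}+A_{2q}+\dots+A_{qq}$ and on all entries of the array other than these $q$ summands. By $(*)$ and exchangeability, the result is at least
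\[ \HH(A_1\mid A_1+\dots+A_q,\ Z_1,\dots,Z_q)-\kappa\ge\sigma/q-\kappa. \]
Hence $\HH(U_1\mid\mathcal C)\ge\sigma/2q-\kappa$.

The variable $U_1$ is a sum of some of the $X_i$. Let $U'$ be the sum of the others. Then $U_1+U'\in B'$ and $\II(U_1;U')\le\kappa$. Choose $U''$ so that $(U_1,U'')$ has the law of $(U_1,U')$ and $U''$ is conditionally independent of $(X_1,\dots,X_s)$ given $U_1$. Then $\II(U_1;U''\mid\mathcal C)\le\kappa$. The affine subspace $W=U_1+U''+W_0$ is a function of $(\mathcal C,U'')$, and it contains the point $U_1+U''$ of $B'$. Therefore
\[ \E\log|B'\cap W|\ge\HH(U_1\mid\mathcal C,U'')\ge(c_2/2q-2\rho)\,b. \]
For small $\rho$ this is at least $\rho(b+2sb)\ge\rho\,(b+\E\log|W|)$. So some value of $W$ has the required property.
\end{proof}

We apply this to autocorrelations. Let $F\colon V\to\mathbb R_{\ge0}$ satisfy $\|F\|_2^2=\sum_xF(x)^2=1$, and put
\[ \beta(t)=\sum_xF(x)F(x+t)\in[0,1],\qquad \mathcal S_\kappa=\{t\in V:\beta(t)\ge e^{-\kappa}\}. \]
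The sets $\mathcal S_\kappa$ are symmetric and contain $0$.

\begin{lm}\label{lm:cs}
Let $\kappa\ge1$, and let $F'\ge0$ satisfy $\|F'\|_2\le1$. Let $B\subset V$ be non-empty, with $\sum_xF(x)F'(x+t)\ge e^{-\kappa}$ for all $t\in B$. Then a proportion at least $e^{-3\kappa}$ of the pairs $(t,t')\in B^2$ have $t-t'\in \mathcal S_{3\kappa}$. In particular, some $t'\in B$ satisfies $|(B-t')\cap \mathcal S_{3\kappa}|\ge e^{-3\kappa}|B|$.
\end{lm}

\begin{proof}
By Cauchy--Schwarz, $\E_{t,t'\in B}\,\beta(t-t')=\|\E_{t\in B}F(\cdot-t)\|_2^2\ge e^{-2\kappa}\ge2e^{-3\kappa}$.
\end{proof}

\begin{prop}\label{prop:sym}
Let $0<\eta,\eps<1$, and let $d\ge\log|V|$ be sufficiently large in terms of $q$, $\eta$ and $\eps$. Suppose that $\sum_{t\in W}\beta(t)\le|W|^{1-\eps}$ for every subspace $W$. Then $\log|\mathcal S_\kappa|\le d^\eta\kappa$ for all $\kappa\ge1$.
\end{prop}

\begin{proof}
By Cauchy--Schwarz, the sum of $\beta$ over a coset of $W$ is at most its sum over $W$. Hence
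\begin{equation}\label{eq:coset}
\log|\mathcal S_\kappa\cap W|\le\kappa+(1-\eps)\log|W|\qquad\text{for every affine subspace }W.
\end{equation}

\emph{Step 1. For each $\rho>0$ there is $\delta=\delta(q,\eps,\rho)>0$ such that, if $\kappa\ge1$ and an affine subspace $W$ satisfies $|\mathcal S_\kappa\cap W|\ge|W|^\rho$, then $\kappa>\delta\log|W|$.}

We follow the iteration used for the asymmetric Balog--Szemer\'edi--Gowers theorem in \cite[\S2.6]{TV}. Put $v=\log|W|$. Let $\alpha>0$ be small, put $\delta=\alpha\,3^{-1/\alpha-2}$, and suppose that $\kappa\le\delta v$. Let $W_0$ be the direction of $W$. For $i\ge1$ put $B_i=\mathcal S_{3^i\kappa}\cap W_0$ and $b_i=\log|B_i|$. By Lemma \ref{lm:cs},
\[ (\rho-\alpha)v\le b_1\le b_2\le\dots\le v. \]
So $b_{i+1}\le b_i+\alpha v$ for some $i\le1/\alpha+1$, and for this $i$ we have $3^{i+1}\kappa\le\alpha v$.

Let $(T_1,T_2)$ be uniform on the pairs in $B_i^2$ with sum in $B_{i+1}$, and put $T_3=-T_1-T_2$. By Lemma \ref{lm:cs}, $\HH(T_1,T_2)\ge2b_i-\alpha v$. Thus $\HH(T_1\mid T_3)\ge b_i-2\alpha v$, and $\Delta\le5\alpha v$ in Lemma \ref{lm:triple}. Let $W'$ be the random subspace given by that lemma. Using \eqref{eq:coset}, we find
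\[ b_i-(2+5C_1)\alpha v\le\HH(T_1\mid T_3,T_1+W')\le\alpha v+(1-\eps)(b_i+5C_1\alpha v). \]
So $\eps(\rho-\alpha)\le(3+10C_1)\alpha$, which is false for small $\alpha$.

\emph{Step 2.} Put $\eta_1=\eta/8$. Fix an even $s$ with $s^{\eta_1}\ge2$, large enough for Proposition \ref{prop:moderate} with exponent $\eta_1$. Let $\rho$ be the constant given there, let $\delta\leq1$ correspond to $\rho$ as in Step 1, and put $L=2s/(\delta\rho)$. We claim that
\begin{equation}\label{eq:grow}
\kappa\ge1,\quad\log|\mathcal S_\kappa|\ge L\kappa\quad\Longrightarrow\quad\log|\mathcal S_{2s\kappa}|\ge s^{1-\eta_1}\log|\mathcal S_\kappa|.
\end{equation}
Let $B=\mathcal S_\kappa$, and let $P$ be the operator which averages over translations by $B$. It is self-adjoint, so Jensen's inequality gives
\[ \E_{t_1,\dots,t_s\in B}\,\beta(t_1+\dots+t_s)=\langle P^sF,F\rangle\ge\langle PF,F\rangle^s\ge e^{-s\kappa}. \]
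Hence a proportion at least $e^{-2s\kappa}\ge|B|^{-\rho}$ of these sums lie in $\mathcal S_{2s\kappa}$. If \eqref{eq:grow} fails, Proposition \ref{prop:moderate} gives an affine subspace $W$ with $|\mathcal S_{2s\kappa}\cap W|\ge|W|^\rho$ and $\log|W|\ge\rho L\kappa=2s\kappa/\delta$. This contradicts Step 1.

\emph{Step 3.} Suppose that $\log|\mathcal S_\kappa|>d^\eta\kappa$, and put $\kappa_i=(2s)^i\kappa$. We show by induction that $\log|\mathcal S_{\kappa_i}|\ge s^{(1-\eta_1)i}d^\eta\kappa$ for all $i$, which is absurd. The inequality for $i$ forces $s^i\le d^2$. So
\[ \log|\mathcal S_{\kappa_i}|/\kappa_i\ge s^{-2\eta_1i}d^\eta\ge d^{\eta/2}\ge L, \]
and \eqref{eq:grow} gives the inequality for $i+1$.
\end{proof}

\section{Centres of symmetry and the density theorem}\label{sec:centres}

Let $\Gamma\subset\GL(V)$ be a subgroup which acts irreducibly and contains an element $g_0$ with $g_0-1$ invertible. For $g\in\Gamma$ and $c,y\in V$ write $g_cy=c+g(y-c)$.

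\begin{thm}\label{thm:centres}
Let $0<\theta,\eps<1$, and let $d=\log|V|$ be sufficiently large in terms of $q$, $\theta$ and $\eps$. Let $C$ and $Y$ be $V$-valued random variables such that $(C,g_CY)$ has the law of $(C,Y)$ for every $g\in\Gamma$. If
\[ \HH(C)\ge d^\theta\,(\II(C;Y)+1), \]
then $Y-C$ takes at least $|V|^{1-3\eps}$ values.
\end{thm}

We need a special case of the Brascamp--Lieb inequality for finite groups (cf.\ \cite{Chr}), which has a short proof by the usual doubling argument.

\begin{lm}\label{lm:bl}
Let $W$ be a subspace and $\lambda=1-\dim W/\dim V$. Every $V$-valued $X$ satisfies
\[ \E_{g\in\Gamma}\HH(gX+W)\ge\lambda\HH(X),\qquad\E_{g\in\Gamma}\HH((g-1)X+W)\ge\tfrac\lambda2\HH(X). \]
\end{lm}

\begin{proof}
Put $\Psi(X)=\lambda\HH(X)-\E_g\HH(gX+W)$, so that $\Psi(gX)=\Psi(X)$. For independent $X$ and $X'$ and a linear map $\phi$,
\[ \HH(\phi X)+\HH(\phi X')\ge\HH(\phi(X+X'))+\HH(\phi X\mid X+X'), \]
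with equality when $\phi$ is the identity. So $\Psi(X)+\Psi(X')$ is at most $\Psi(X+X')$ plus the average of $\Psi$ over the conditional laws of $X$ given $X+X'$.

Among the maximizers of $\Psi$ choose $X$ of largest entropy. Let $X'$ be an independent copy of $gX$. Then $X+X'$ is also a maximizer, so $\HH(X+X')=\HH(X)$. This means that the law of $X$ is invariant under translation by $g(x-x')$ for all $x,x'$ in its support. As $g$ is arbitrary and $\Gamma$ is irreducible, $X$ is constant or uniform on $V$. In both cases $\Psi(X)=0$, which proves the first inequality.

For the second, apply the first to $(g_0-1)X$ and use $g(g_0-1)=(gg_0-1)-(g-1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:centres}]
We may replace the law of $(C,Y)$ by any law supported on the original support.

\emph{Step 1. Flattening.} Let $\mu$ be the law of $C$, and put $U=\lfloor-\log\mu(C)\rfloor$. Since $\E U\le d$, we have $\HH(U)\le\log(d+1)+1$. Let $D_u$ be the set of values of $C$ for which $U=u$, and put
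\[ \kappa_u=\log|D_u|-\HH(C\mid Y,U=u)+1\ge1. \]
Since $\log|D_u|\le u+1$, we have $\E\kappa_U\le\II(C;Y)+\HH(U)+2$. Also $\E\log|D_U|\ge\HH(C)-\HH(U)$. For large $d$, some $u$ therefore satisfies $\log|D_u|\ge d^{\theta/2}\kappa_u$. Condition on $U=u$, which preserves the invariance. We now have a set $D$ and a number $\kappa\ge1$ with
\begin{equation}\label{eq:flat}
C\in D,\qquad\HH(C\mid Y)\ge\log|D|-\kappa,\qquad\log|D|\ge d^{\theta/2}\kappa.
\end{equation}

\emph{Step 2. An extremal law.} The group $\Gamma$ acts on pairs by $(c,y)\mapsto(c,g_cy)$. Among the invariant laws on the present support, choose one, $P$, that maximizes $h=\HH(C\mid Y)$. Then \eqref{eq:flat} still holds. Let $\pi$ be the law of $Y$.

Vary the masses of the orbits in the support of $P$. We find that $-\log P(c,y)+\E_g\log\pi(g_cy)$ is constant on this support. Its mean under $P$ is $h$. So $P(c,y)=e^{-h}\prod_g\pi(g_cy)^{1/|\Gamma|}$ there. Summing over $c$ gives
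\begin{equation}\label{eq:el}
\pi(y)\le e^\kappa\,\E_{c\in D}\prod_{g\in\Gamma}\pi(g_cy)^{1/|\Gamma|}\qquad\text{for all }y\in V.
\end{equation}

\emph{Step 3. An extremal subspace.} Let $\pi_W$ denote the image of $\pi$ on $V/W$. Choose a subspace $W$ that maximizes $\|\pi_W\|_2^2\,|W|^{\eps-1}$. Comparing with the zero subspace gives
\[ \HH(Y)\ge-\log\|\pi\|_2^2\ge(1-\eps)\log|W|. \]
By \eqref{eq:flat}, $\II(C;Y)\le\kappa\le d^{1-\theta/2}$. So if $|W|\ge|V|^{1-\eps}$, then
\[ \HH(Y-C)\ge\HH(Y\mid C)\ge(1-\eps)^2d-d^{1-\theta/2}\ge(1-3\eps)d, \]
and we are done. Assume from now on that $|W|<|V|^{1-\eps}$.

Put $F=\pi_W/\|\pi_W\|_2$, a function on $V/W$, and define $\beta$ and $\mathcal S_u$ from $F$. For $W'\supset W$, the choice of $W$ gives
\[ \sum_{t\in W'/W}\beta(t)=\|\pi_{W'}\|_2^2/\|\pi_W\|_2^2\le|W'/W|^{1-\eps}. \]
By Proposition \ref{prop:sym}, $\log|\mathcal S_u|\le d^{\theta/4}u$ for all $u\ge1$.

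For $g\in\Gamma$, define functions on $V/W$ by
\[ F_g(x+W)=\pi_{gW}(gx+gW)/\|\pi_W\|_2,\qquad\beta_g(t)=\sum_xF(x)F_g(x+t). \]
Since $|gW|=|W|$, the choice of $W$ gives $\|F_g\|_2\le1$, and so $\beta_g\le1$. Put $r=6d^{\theta/4}+1$. By Lemma \ref{lm:cs}, for $u\ge1$ there are at most $e^{3u}|\mathcal S_{3u}|\le e^{(r-1)u}$ elements $t$ with $\beta_g(t)\ge e^{-u}$. Hence
\begin{equation}\label{eq:moment}
\sum_t\beta_g(t)^r\le\sum_{u=1}^\infty e^{(r-1)u-r(u-1)}\le e^r.
\end{equation}

\emph{Step 4. Contradiction.} We have $g_cy=g\big(y+(g^{-1}-1)c\big)$. Multiply \eqref{eq:el} by $F(y+W)$, sum over $y\in V$, and apply H\"older's inequality. After dividing by $\|\pi_W\|_2$ we get
\[ 1\le e^\kappa\,\E_{c\in D}\prod_g\beta_g\big((g^{-1}-1)c+W\big)^{1/|\Gamma|}. \]
So the product is at least $e^{-2\kappa}$ on a set $D'\subset D$ with $|D'|\ge e^{-2\kappa}|D|$. Let $X$ be uniform on $D'$, and put $t_g=(g^{-1}-1)X+W$. By \eqref{eq:moment} and Gibbs' inequality,
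\[ \HH(t_g)\le r\,\E[-\log\beta_g(t_g)]+r. \]
Average over $g$ and use Lemma \ref{lm:bl}:
\[ \tfrac\eps2\,(\log|D|-2\kappa)\le\E_g\HH(t_g)\le r(2\kappa+1)\le3r\kappa. \]
For large $d$ this contradicts $\log|D|\ge d^{\theta/2}\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dens}]
Regard $V=k^N$ as an $\F_q$-vector space, and let $\Gamma=\mu_M^N\rtimes\mathfrak S_N$. Since $k=\F_q[\mu_M]$, the group $\Gamma$ acts irreducibly. For $g_0$ take any scalar in $\mu_M\sm\{1\}$. Let $(c,Y)$ be as in Proposition \ref{prop:hidden}, and put $C=(c,\dots,c)$. For large $j$ the hypotheses of Theorem \ref{thm:centres} hold with $\theta/4$ in place of $\theta$. Apply that theorem with $\eps/3N$ in place of $\eps$, assuming as we may that $\eps<1$. Then $Y-C$ takes at least $Q^{N-\eps}$ values, and each of them has the required property by Proposition \ref{prop:hidden}(i).
\end{proof}

\section{Realization of the unramified extensions}\label{sec:real}

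\subsection{Reduction to the rational field}

Put $\Omega=\Q_{\{p,\ell\}}$. In Theorem \ref{thm:main} we have $\Omega\subset K_S$, and every $\fp\notin S$ lies over a prime $q\ne p,\ell$. So it suffices to show that the residue field $k_\Omega$ of $\Omega$ at $w$ is $\overline\F_q$. This field contains all the $k_j$, so its degree over $\F_q$ is divisible by every power of $p$. It remains to show that the degree is divisible by any given integer $m$ prime to $p$. Since $p$ and $\ell$ play symmetric roles in the theorem, we may assume that $p>\ell$.

\subsection{A family of curves}

Let $N\ge5$ be prime to $p$. Over $\Z[1/p\ell]$, let $\cU\subset\mathbb A^N$ be the space of $N$-tuples with distinct coordinates. Let $\cU'$ be the space of monic polynomials of degree $N$ with invertible discriminant. The map $\cU\to\cU'$, $y\mapsto\prod_i(x-y_i)$, is an $\mathfrak S_N$-torsor.

The smooth projective models $X_f$ of the curves $v^p=f(x)$ form a smooth proper family over $\cU'$, of genus $(p-1)(N-1)/2$. The $\ell$-torsion of its Jacobian $J$ is finite \'etale over $\cU'$. We obtain a representation
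\[ \varrho\colon\pi_1(\cU')\to\GL(J[\ell]). \]
Base points will be suppressed.

\begin{lm}\label{lm:braid}
Every even permutation in $\mathfrak S_N$ is induced by a braid in $\pi_1(\cU'(\mathbb C))$ that acts trivially on $J[\ell]$.
\end{lm}

\begin{proof}
The permutations induced by such braids form a normal subgroup of $\mathfrak S_N$. It is enough to show that this subgroup is non-trivial.

Let $\nu\in\{2,3\}$ be prime to $p$. The preimage in $X_f$ of a disc containing $\nu$ roots of $f$ has connected boundary. So its first homology is a direct summand of $H_1(X_f,\overline\F_\ell)$, and the braids supported in the disc act trivially on the complementary summand. On the homology of the preimage they act by the sum of the reduced Burau representations of $B_\nu$ at the primitive $p$-th roots of unity $\zeta\in\overline\F_\ell$ (cf.\ \cite{Mc}). For $\nu=2$ this representation is $\sigma_1\mapsto-\zeta$. For $\nu=3$ it is
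\[ \sigma_1\mapsto\begin{pmatrix}-\zeta&1\\0&1\end{pmatrix},\qquad\sigma_2\mapsto\begin{pmatrix}1&0\\\zeta&-\zeta\end{pmatrix}. \]

If $\ell=2$, then $\sigma_1^p$ acts trivially and induces a transposition, so we are done.

If $\ell$ is odd, then $p\ge5$. Let $H_\zeta$ be the finite group generated by the two matrices above. It is irreducible, because $1+\zeta+\zeta^2\ne0$. Both generators have projective order $2p\ge10$. So the projective image of $H_\zeta$ is not dihedral, and it is not $\mathfrak A_4$, $\mathfrak S_4$ or $\mathfrak A_5$. By Dickson's classification it is $\mathrm{PSL}_2$ or $\mathrm{PGL}_2$ of a finite field with more than three elements. Hence $[H_\zeta,H_\zeta]\subset\mathrm{SL}_2$ has no composition factor of order $3$.

The commutator subgroup of the image of $B_3$ in $\prod_\zeta H_\zeta$ is a subdirect product of the groups $[H_\zeta,H_\zeta]$. So it has no composition factor of order $3$ either, and cannot map onto $\mathfrak A_3$. Therefore $B_3\to\mathfrak S_3$ does not factor through this image, as required.
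\end{proof}

Let $\Lambda$ and $\Lambda'$ be the rings of integers of the unramified extensions of $\Q_q$ with residue fields $k=k_j$ and $\overline\F_q$. Put $G=\varrho(\pi_1(\cU_{\Lambda'}))$. This group does not depend on $j$. The elements of $\pi_1(\cU_\Lambda)$ that lie over the Frobenius of $k$ map under $\varrho$ onto a coset $\Phi_j$ of $G$.

\begin{lm}\label{lm:coset}
There is $N\geq5$ prime to $p$ such that, for every $j$, the coset $\Phi_j$ contains an element of order divisible by $m$.
\end{lm}

\begin{proof}
Let $m'>\max(6,p)$ be a multiple of $(p-1)m$. By Zsigmondy's theorem there is a prime $r$ modulo which $q$ has order $m'$. Then $r>p>\ell$ and $r\ne q$. Since $[k:\F_q]$ divides $(p-1)p^{j-1}$, the order of $Q$ modulo $r$ is divisible by $m$.

Take $N=r^2$, and consider the point $f=x^N-1$ of $\cU'(k)$. Let $\varphi$ be the image under $\varrho$ of its Frobenius element. Multiplying $x$ by a primitive $r$-th root of unity defines an automorphism $\xi$ of order $r$ of $X_f$ over $\overline\F_q$. It acts non-trivially on the $\ell$-adic Tate module, because the genus is at least $2$. Since $r\ne\ell$, it also acts non-trivially on $J[\ell]$. As $\varphi\xi\varphi^{-1}=\xi^Q$, the order of $\varphi$ is divisible by $m$.

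The discriminant of $x^N-1$ over $\Z$ is $N^N$, which is a square. So Frobenius permutes the roots evenly. Multiply the Frobenius element by the image in $\pi_1(\cU'_\Lambda)$ of a braid from Lemma \ref{lm:braid}, chosen to cancel this permutation. The product lies in $\pi_1(\cU_\Lambda)$, lies over the Frobenius of $k$, and still maps to $\varphi$. So $\varphi\in\Phi_j$.
\end{proof}

Fix this $N$.

\begin{lm}\label{lm:line}
Let $L\subset\mathbb A^N_k$ be a line which meets each hyperplane $y_a=y_b$ in exactly one point, these points being distinct. Then the restriction of $\varrho$ to $L\cap\cU_k$ is tamely ramified, also at infinity, and its geometric monodromy group is $G$.
\end{lm}

\begin{proof}
The connected $G$-cover of $\cU_{\Lambda'}$ defined by $\varrho$ is normal. It has a $\Lambda'$-point, since $\Lambda'$ is strictly henselian. So its generic fibre is geometrically connected.

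Lift $L$ to a line over $\Lambda'$. Its projective closure meets the hyperplanes $y_a=y_b$ and the hyperplane at infinity in disjoint sections. By Zariski's theorem \cite[Chapter 4, \S3]{Di}, the fundamental group of the complement of a complex projective hypersurface is generated by loops in any line transversal to it. So the cover remains connected over the geometric generic fibre of the lifted line. It is tame along the sections, by Abhyankar's lemma. By Grothendieck's specialization theorem \cite[XIII, 2.10]{SGA1}, it remains connected and tame over the geometric special fibre.
\end{proof}

\subsection{A power saving}

Theorem \ref{thm:dens} does not give positive density, so Chebotarev's theorem for a single cover is not enough. We use the action of $\mu_M^N$ to produce about $\log Q$ independent covers, and then sieve in the manner of \cite{Ko}. Call $y\in k^N$ \emph{exceptional} if no point of $\mu_M^N\,y\cap\cU(k)$ has a Frobenius element whose order on $J[\ell]$ is divisible by $m$.

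\begin{prop}\label{prop:sieve}
There is $\delta>0$, independent of $j$, such that the number of exceptional points of $k^N$ is $O(Q^{N-\delta})$ as $j\to\infty$.
\end{prop}

\begin{proof}
Let $e=\lfloor\alpha\log Q\rfloor$, where $\alpha>0$ is a constant so small that $Ne<M$ and $|G|^e\le Q^{1/4}$. Let $\zeta$ generate $\mu_M$, and put
\[ g_\nu=(\zeta^\nu,\zeta^{2\nu},\dots,\zeta^{N\nu})\in\mu_M^N\qquad(1\le\nu\le e). \]
The complement of $g_\nu^{-1}\cU_k$ is the union of the hyperplanes $y_a=\zeta^{(b-a)\nu}y_b$ with $a<b$. These $e\binom N2$ hyperplanes are distinct.

Choose $u,v\in k^N$ uniformly at random. Except with probability $O(e^2/Q)$, the line $t\mapsto u+tv$ meets each of these hyperplanes in one point, and these points are distinct. Fix such a line. Let $\varrho_\nu$ be the pull-back of $\varrho$ under $t\mapsto g_\nu(u+tv)$.

By Lemma \ref{lm:line}, each $\varrho_\nu$ is tame with geometric monodromy group $G$. The finite branch loci of the $\varrho_\nu$ are pairwise disjoint. The affine line over $\overline\F_q$ has no non-trivial connected tame \'etale cover, so the inertia groups at the finite branch points of $\varrho_\nu$ generate $G$. These inertia groups act trivially in the other $\varrho_{\nu'}$. Therefore $(\varrho_1,\dots,\varrho_e)$ has geometric monodromy group $G^e$, and its Frobenius coset is $\Phi_j^e$.

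By the Riemann--Hurwitz formula, the corresponding $G^e$-cover has genus $O(e|G|^e)=o(\sqrt Q)$. By Weil's bound, each of its twists has at most $2Q$ rational points when $j$ is large. So for any subset $\mathcal B\subset\Phi_j^e$ that is stable under $G^e$-conjugation, at most $2Q\,|\mathcal B|/|G|^e$ of the unramified $t\in k$ have their Frobenius in $\mathcal B$.

Take for $\mathcal B$ the tuples with no entry of order divisible by $m$. By Lemma \ref{lm:coset}, $|\mathcal B|\le(|G|-1)^e$. Hence the number of $t\in k$ for which $u+tv$ is exceptional is at most
\[ 2Q(1-1/|G|)^e+O(e)=O(Q^{1-\delta}),\qquad\delta=\min(\alpha/|G|,1/2). \]
Since $u+tv$ is uniform on $k^N$ for each $t$, averaging over $(u,v)$ proves the proposition.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:dens} with $\eps=\delta/2$. For large $j$, Proposition \ref{prop:sieve} shows that one of the points it provides is not exceptional. So there is $y\in\cU(k_j)$ such that $\{y_1,\dots,y_N\}$ is liftable and the Frobenius of $k_j$ acts on $J_y[\ell]$ with order divisible by $m$.

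Choose $a_1,\dots,a_N\in\cO$ with unit differences such that $y_i=u\bar a_i+v$, where the bar denotes reduction modulo $w$. After an affine substitution over $\cO$ we may assume that $a_1=0$ and $a_2=1$. Then $u$, $v$ and all the $\bar a_i$ lie in $k_j$. Since $u$ is a $p$-th power in $k_{j+1}$, the curves attached to $y$ and to $\bar a$ are isomorphic over $k_{j+1}\subset k_\Omega$.

The point $a$ lies in $\cU(\cO[1/\ell])$, so $J_a[\ell]$ is finite \'etale over $\cO[1/\ell]$. All its points are therefore rational over $\Omega$. Reducing modulo $w$, we see that all points of $J_y[\ell]$ are rational over $k_\Omega$. Hence $m$ divides $[k_\Omega:k_j]$, as was to be shown.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(i) For $\fp\notin S$ this is Theorem \ref{thm:main}. If $\fp\in S$ lies over the prime number $q$, then $K_S\supset\Q_{\{p,\ell,q\}}$, and \cite[Th\'eor\`eme A]{CC} applies. At the archimedean primes it suffices to note that $K_S\supset\mu_{p^\infty}$.

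(ii) By (i), $\Omega$ is totally imaginary and its local degree at each finite prime is divisible by every integer. Let $L$ be algebraic over $\Omega$. A Brauer class of $L$ comes from a class over a number field $L_0\subset L$, and this class has only finitely many non-zero local invariants. All of them are killed in $L_0E$ for a sufficiently large finite Galois subextension $E$ of $\Omega/\Q$. By the Albert--Brauer--Hasse--Noether theorem the class splits over $L_0E\subset L$. The assertion on the absolute Galois group follows from \cite[II, \S3.1]{Se}.
\end{proof}

\end{document}
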